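\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bE}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\own}{\mathsf{own}}
\newcommand{\lin}{\mathsf{line}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title{A counterexample to Larman's conjecture for intersecting hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kahn and Kalai disproved Larman's combinatorial form of Borsuk's conjecture in 1993, but left open the case $t=1$: can every uniform intersecting hypergraph on $n$ vertices be split into $n$ parts which are $2$-intersecting? We show that the answer is no. For all large $n$, more than $n^{1+1/500}$ parts may be needed.
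\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a hypergraph on $n$ vertices. It is \emph{$r$-uniform} if all its edges have size $r$, and \emph{$t$-intersecting} if any two edges have at least $t$ common vertices. For $t=1$ we simply call it \emph{intersecting}. Let $b(n)$ be the least number such that the edges of every $r$-uniform intersecting hypergraph on $n$ vertices, for every $r\ge 2$, can be partitioned into at most $b(n)$ parts which are $2$-intersecting. Equivalently, we color the edges so that two edges with exactly one common vertex get different colors.

Larman observed that, for $0$--$1$ vectors of constant weight, Borsuk's conjecture says that every uniform $t$-intersecting hypergraph splits into $n$ parts which are $(t+1)$-intersecting. Kahn and Kalai \cite{KK93} disproved this with $t$ linear in $n$. They singled out the first case as open, noting its similarity to the Erd\H{o}s--Faber--Lov\'asz conjecture.

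\begin{conjecture}[Larman, $t=1$]\label{conj}
For every $n$ we have $b(n)\le n$.
\end{conjecture}

Projective planes need $n$ parts. F\"uredi and Seymour proposed the stronger statement that there are $n$ pairs of vertices such that every edge contains one of them. This was refuted by Kahn and Kalai \cite{KK94}; see also Alon \cite{Alon}. That result does not decide Conjecture~\ref{conj}, since the edges of a $2$-intersecting family need not have a common pair. The problem is posed again in \cite[Section 2.2]{Kalai} and, as the ``restricted'' Larman conjecture, in \cite[Conjecture 4.8]{survey}. Its companion, the Erd\H{o}s--Faber--Lov\'asz conjecture, has been proved for large $n$ \cite{EFL}.

We show that Conjecture~\ref{conj} fails by a power of $n$.

\begin{theorem}\label{main}
For all sufficiently large $n$ we have
$$
b(n)>n^{1+1/500}.
$$
\end{theorem}

Adding the same $t-1$ new vertices to every edge shows that Larman's conjecture is false for every fixed $t\ge1$. We have not optimized the exponent. It cannot exceed $4/3$; see Section~\ref{ub}.

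\section{Preliminaries}

\subsection{Notation}
Throughout, $M$ is a large power of $16$, and asymptotic notation refers to $M\to\infty$. We set
\begin{gather*}
m=M^{240},\qquad q=M^{215},\qquad Q=M^{242},\qquad k=mQ/q=M^{267},\\
c=M^{483},\qquad d=M^{10^6},\qquad p=300\log_2M.
\end{gather*}
Our hypergraph will have $M^{482+o(1)}$ vertices, which we call \emph{points}, and will need more than $c$ colors.

Let $\cA$ be a nonempty subset of a Boolean cube, and let $\omega$ be uniform on $\cA$. The \emph{deficit} of a set $B$ of bits is $\df(B)=|B|\ln 2-\Ent(\omega_B)$, where $\Ent$ is entropy with natural logarithms. The deficit is nondecreasing in $B$.

\subsection{Background facts}
We use the usual Chernoff and Hoeffding bounds, and McDiarmid's inequality: if changing the $i$th of several independent variables changes a function by at most $c_i$, then the function exceeds its mean by $a$ with probability at most $\exp(-2a^2/\sum c_i^2)$. We also need two standard facts about entropy.

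\begin{proposition}\label{entropy}
Suppose that $\cA$ has density $\mu$ in its cube, and let $B$ be a set of bits.
\begin{enumerate}
\item The total variation distance of $\omega_B$ from uniform is at most $\sqrt{\df(B)/2}$.
\item If $S$ is a random set containing each bit with probability at most $\eta$, then
$$\bE[\df(B\cup S)]\le \df(B)+\eta\ln(1/\mu).$$
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) is Pinsker's inequality. Part (2) is a form of Shearer's inequality \cite{CGFS}. Order the bits with $B$ first, and give bit $b$ the weight $\ln2-\Ent(\omega_b\mid\text{all earlier bits})\ge0$. The weights sum to $\ln(1/\mu)$. By the chain rule, $\df(B\cup S)-\df(B)$ is at most the weight of $S\setminus B$.
\end{proof}

Several other ingredients have known antecedents. The choice of a maximal kernel in Proposition~\ref{tables} is the spreadness argument used in \cite{ALWZ,KZ}. Property (H4) below is a discrepancy bound for cylinder intersections, in the sense of \cite{BNS}. One of our gadgets uses complements of cuts in a complete graph, and cuts are the sets used in \cite{KK93}. We also force intersections by making each edge meet fixed random parts of other edges. We recall this device from Alon's treatment of the pair-covering problem \cite{Alon}, and claim no novelty for it.

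\section{Main result}

In this section we prove Theorem~\ref{main}. An edge will be specified by a \emph{type} and a \emph{configuration}. The type provides one point for each of a list of \emph{columns}, and the configuration selects the columns that are used. We will show that any coloring behaves, on a typical type, like a cover by a short list of pairs of columns. We then find edges of that type which avoid every pair on the list.

\subsection{Types, columns and points}
Fix a set $W$ of size $p^2$ and disjoint pairs $e_1,\dots,e_{2p}\subseteq W$. Let $\Lambda=\{\own,\lin\}\cup\binom W5$. There are $240$ disjoint groups of \emph{coordinates}. The first group is $[M]\times\Lambda$, and the others are copies of $[M]$. A \emph{type} assigns a string of $\log_2d$ binary digits to each coordinate. The number $N$ of types satisfies $\ln N=M^{1+o(1)}$.

A \emph{direction} is a set consisting of one coordinate from each group. We write it as $\delta=(J,\lambda)$, with $J\in[M]^{240}$ and $\lambda\in\Lambda$. A \emph{$\delta$-fiber} is a class of $d^{240}$ types which agree outside $\delta$. Two types, possibly equal, are \emph{close} if they lie in a common fiber, and \emph{far} otherwise.

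A \emph{test} $\theta$ is a pair of digit positions in two different coordinates of the same group. It has a value $\theta(\sigma)\in\{0,1\}^2$ on each type $\sigma$. Thus $\sigma,\tau$ are far if and only if $\theta(\tau)=\overline{\theta(\sigma)}$ for some test $\theta$, where the bar flips both digits.

Each column $v$ has a set $I(v)$ of ignored coordinates, a range $Y_v$, and a function $h_v$ from types to $Y_v$ which depends only on the coordinates outside $I(v)$. There are three kinds of columns.

\begin{itemize}
\item \emph{Main columns.} There are $k$ \emph{untagged} main columns, and for each $J$ there is a further set $U_J$ of $Q/q$ main columns. This makes $2k$ in all. Each has range $[q]$ and
$$I(v)=(I_1\times\{\lin\})\sqcup I_2\sqcup\dots\sqcup I_{240},$$
where the sets $I_i\subseteq[M]$ depend on $v$ and have size $M^{1/4}$.
\item \emph{Own columns.} For each $J$ there is a column $u_J$. The set $I(u_J)$ is the direction $(J,\own)$, and the range is $U_J\times[q]$, which has size $Q$.
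\item \emph{Auxiliary columns.} For each $J$ and $e\in\binom W2$ there is a column $(J,e)$ with range $[Q]$. It ignores the union of the directions $(J,S)$ with $e\subseteq S\in\binom W5$. If $e$ is one of the $e_j$, it also ignores the direction $(J,\lin)$.
\end{itemize}
For each $J$ there is also a test $\theta_J$, whose two coordinates are ignored neither by $u_J$ nor by any column of $U_J$.

A direction $\delta$ \emph{shares} the column $v$ if $\delta\subseteq I(v)$. Let $D(v)$ be the set of directions sharing $v$, and let $L_J$ be the set of main columns shared by $(J,\lin)$. The full lists of shared columns are as follows:
\begin{itemize}
\item $(J,\own)$ shares only $u_J$;
\item $(J,\lin)$ shares $L_J$ and the $2p$ columns $(J,e_j)$;
\item $(J,S)$ shares the ten columns $(J,e)$ with $e\subseteq S$.
\end{itemize}
We always have $|D(v)|\le M^{60}$, with equality for main columns.

\begin{proposition}\label{design}
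The tests $\theta_J$ and the sets $I(v)$ can be chosen so that the following hold.
\begin{enumerate}
\item Every $L_J$ has size at least $2$, and distinct main columns satisfy $|D(v)\cap D(v')|=O(1)$.
\item For every test $\theta$ and every set $X$ of at most $p$ coordinates, at least $M^{237.5}$ values of $J$ satisfy $\theta_J=\theta$ and $I(u_J)\cap X=\emptyset$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose the tests, and then the sets $I_i$, independently and uniformly subject to the stated conditions. Each untagged column lies in $L_J$ with probability $M^{-180}$, so with high probability all the $L_J$ are large. For two main columns and a given $i$, their sets $I_i$ have at least $1100$ common elements with probability at most $(2M^{-1/2})^{1100}=o(k^{-2})$. This gives (1).

For (2), all but $o(m)$ of the sets $I(u_J)$ avoid $X$ and the coordinates of $\theta$. Each such $J$ has $\theta_J=\theta$ with probability at least $M^{-2-o(1)}$. Apply Chernoff's bound, and take a union bound over the $\exp(O(\ln^2M))$ choices of $\theta$ and $X$.
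\end{proof}

Fix such a choice. By part (1) and the lists of shared columns, any two distinct columns satisfy
\begin{equation}\label{overlap}
|D(v)\cap D(v')|=o(|D(v)|).
\end{equation}

The point of type $\sigma$ in column $v$ is
$$
\pi(\sigma,v)=\begin{cases}
(v,h_v(\sigma)) & \text{if $v$ is untagged or auxiliary},\\
(v,h_v(\sigma),\theta_J(\sigma)) & \text{if $v\in U_J$},\\
(w,a,\overline{\theta_J(\sigma)}) & \text{if $v=u_J$ and $h_v(\sigma)=(w,a)$}.
\end{cases}
$$
The number of possible points is $5kq+m\binom{p^2}2Q=M^{482+o(1)}$.

\begin{observation}\label{points}
If $\sigma,\tau$ are close and $\pi(\sigma,v)=\pi(\tau,v')$, then $v=v'$ and $h_v(\sigma)=h_v(\tau)$. If $\sigma,\tau$ lie in a $\delta$-fiber and $\delta$ shares $v$, then $\pi(\sigma,v)=\pi(\tau,v)$.
\end{observation}
\begin{proof}
Two different columns can give the same point only if one is $u_J$, the other is in $U_J$, and $\theta_J(\tau)=\overline{\theta_J(\sigma)}$. The types are then far. The second claim holds because $\pi(\sigma,v)$ depends only on coordinates outside $I(v)$.
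\end{proof}

For far types $\sigma,\tau$, let $C(\sigma,\tau)$ be the set of main columns $v$ such that $\pi(\sigma,v)=\pi(\tau,u_J)$ for some $J$.

\begin{proposition}\label{hash}
The functions $h_v$ can be chosen with the following properties.
\begin{itemize}
\item[(H1)] Any two types $\sigma,\tau$ satisfy $h_v(\sigma)=h_v(\tau)$ for at least $M^{52}/2$ untagged columns $v$.
\item[(H2)] For every type $\sigma$ and every set $Z$ of at most $M^{35}$ main columns, fewer than $M^{14}$ types $\tau$ far from $\sigma$ satisfy $|C(\sigma,\tau)\setminus Z|<M^{22}$.
\item[(H3)] Prescribe the values of $h_v$ for at most $1101$ columns $v$ not shared by $\delta$. In any $\delta$-fiber, the proportion of types taking all these values is at most $2\prod_v|Y_v|^{-1}$.
\item[(H4)] Let $1\le s\le3$, let $v_1,\dots,v_s$ be distinct columns, and let $\delta_1,\dots,\delta_s$ be directions, none of which shares $v_s$. Let $\phi_j$ be a function from types to $Y_{v_j}\cup\{*\}$ which is constant on $\delta_j$-fibers. Then, for a uniformly random type,
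$$
\Pr(h_{v_j}=\phi_j\text{ for all }j\le s)\le
\frac{\Pr(h_{v_j}=\phi_j\text{ for all }j<s,\ \phi_s\ne*)}{|Y_{v_s}|}+M^{-2000}.
$$
\end{itemize}
\end{proposition}
\begin{proof}
For each $v$ and each assignment to the coordinates outside $I(v)$, choose the corresponding entry of $h_v$ independently and uniformly. We show that each property holds with probability $1-o(1)$.

For (H1), the untagged columns agree independently, each with probability at least $1/q$. Since $k/q=M^{52}$, Chernoff's bound permits a union bound over the $N^2$ pairs.

For (H2), fix the functions of the main columns. Also fix $\sigma$, $Z$ and a set of $M^{14}$ types far from $\sigma$. Any set of $\ell$ types has a member which can be distinguished from all the others using at most $\log_2\ell$ coordinates: repeatedly take a nonconstant coordinate and pass to its smallest nonempty class. We can therefore order our types as $\tau_1,\tau_2,\dots$ so that $\tau_i$ is distinguished from all earlier ones by a set $X_i$ of at most $p$ coordinates.

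For each $i$, take a test with complementary values on $\sigma$ and $\tau_i$. Consider those $J$ for which $\theta_J$ is this test, $I(u_J)\cap X_i=\emptyset$, and $U_J\cap Z=\emptyset$. By Proposition~\ref{design} there are at least $M^{237.5}/2$ of them. Over all such pairs $(i,J)$, the values $h_{u_J}(\tau_i)$ come from distinct entries, so they are independent. Each has the form $(v,h_v(\sigma))$ with probability $1/q$, and it then contributes the column $v\in U_J$ to $C(\sigma,\tau_i)\setminus Z$. Hence all the sets $C(\sigma,\tau_i)\setminus Z$ are smaller than $M^{22}$ with probability at most $\exp(-M^{22}\cdot M^{14})$. There are only $\exp(M^{35+o(1)})$ choices of $\sigma$, $Z$ and the $\tau_i$.

For (H3), the proportion has mean $\prod_v|Y_v|^{-1}\ge Q^{-1101}$. The entries of each prescribed $h_v$ partition the fiber into classes of relative size at most $1/d$. So McDiarmid's inequality applies with $\sum c_i^2\le1101/d$, and the failure probability is at most $\exp(-2dQ^{-2202}/1101)\le\exp(-M^2)$. There are $NM^{O(1)}$ cases.

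For (H4), choose a coordinate in $\delta_j\setminus I(v_s)$ for each $j$. Let $X$ be the set of chosen coordinates, and let $\ell=|X|$. Fix all coordinates outside $X$, and all functions $h_v$ with $v\ne v_s$. On the remaining $d^\ell$ types the values of $h_{v_s}$ are independent. For given $\phi_1,\dots,\phi_s$, Hoeffding's bound shows that the inequality restricted to these types fails with probability at most $\exp(-2M^{-4000}d^\ell)$. Each $\phi_j$ is independent of some coordinate in $X$, so these functions have at most $(Q+1)^{3d^{\ell-1}}$ possible restrictions. Take a union bound over the restrictions and the $NM^{O(1)}$ other choices. Then average over the coordinates outside $X$.
\end{proof}

Fix such functions from now on.

\subsection{The hypergraph}
For each $J$, choose $p$-element sets $\alpha_J(i)\subseteq[2p]$, for $0\le i\le|L_J|$, such that
\begin{equation}\label{code}
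\alpha_J(i)\cap\alpha_J(i')=\emptyset\quad\Longleftrightarrow\quad i+i'=|L_J|+1\text{ and }i\ne i'.
\end{equation}
This is possible because two such sets are disjoint exactly when they are complementary, and there are more than $2k+1$ complementary pairs.

Call one element of each $e_j$ \emph{dependent}. A \emph{configuration} $\omega$ consists of a bit $x_v$ for each main column $v$, and a bit $y_{J,w}$ for each $J$ and each $w\in W$ which is not dependent. We extend $y_J$ to all of $W$ by the rule
$$
y_J\text{ is constant on }e_j\quad\Longleftrightarrow\quad j\in\alpha_J\Bigl(\sum_{v\in L_J}x_v\Bigr).
$$
The configuration \emph{selects} all own columns, the main columns with $x_v=1$, and the auxiliary columns $(J,e)$ for which $y_J$ is constant on $e$. Put
$$
A(\sigma,\omega)=\{\pi(\sigma,v):\omega\text{ selects }v\}.
$$
By Observation~\ref{points}, the size of this set is the number of selected columns. Let $r$ be an integer nearest to the mean of this number over all configurations.

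For each unordered pair of far types $\sigma,\tau$ we will choose a \emph{flag} $f(\sigma,\tau)$. This is an untagged column $v$ with $h_v(\sigma)=h_v(\tau)$. The choice is made in Proposition~\ref{flags}. A configuration is \emph{valid} for $\sigma$ if, for every $\tau$ far from $\sigma$, it selects a column of $C(\sigma,\tau)\cup\{f(\sigma,\tau)\}$. Our hypergraph is
$$
H=\{A(\sigma,\omega):\omega\text{ is valid for }\sigma\text{ and }|A(\sigma,\omega)|=r\}.
$$

\begin{proposition}\label{intersecting}
For any choice of flags, $H$ is intersecting.
\end{proposition}
\begin{proof}
Consider edges $A(\sigma,\omega)$ and $A(\tau,\omega')$, with valid configurations. First suppose that $\sigma,\tau$ are far. If $\omega$ selects a column of $C(\sigma,\tau)$, or $\omega'$ selects a column of $C(\tau,\sigma)$, then the edges meet, since own columns are always selected. Otherwise both configurations select the flag, and the edges meet there.

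Now suppose that $\sigma,\tau$ lie in a $\delta$-fiber. By Observation~\ref{points}, it suffices to find a column shared by $\delta$ which both configurations select. For $\delta=(J,\own)$, take $u_J$. For $\delta=(J,S)$, two of the five elements $w\in S$ have the same value of $(y_{J,w},y'_{J,w})$, and they give the required auxiliary column. For $\delta=(J,\lin)$, suppose that no column of $L_J$ is selected by both. Then the two sums over $L_J$ total at most $|L_J|$, so by \eqref{code} both configurations select some $(J,e_j)$.
\end{proof}

\subsection{A color class within a fiber}
A \emph{subcube} is a set of configurations obtained by fixing some of the bits $x_v$, with at most $M^{14}$ of them fixed to $1$. All other bits are \emph{free}. A \emph{sample} is a subset of density at least $M^{-700}$ in a specified subcube. Deficits of a sample are computed in that subcube.

For $\delta\in D(v)$ we define a set $B(\delta,v)$ of bits in three cases, and leave it undefined otherwise.
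\begin{itemize}
\item If $v$ is an own column, it is empty.
\item If $v$ is a main column and $\delta=(J,\lin)$, it consists of the bits $x_w$ with $w\in L_J\setminus\{v\}$.
\item If $v=(J,e)$, $\delta=(J,S)$, and $S\setminus e$ has no dependent element, it consists of the three bits $y_{J,w}$ with $w\in S\setminus e$.
\end{itemize}

\begin{definition}
A sample is \emph{$(\delta,v)$-smooth} if all its members select $v$, the set $B(\delta,v)$ is defined and consists of free bits, and $\df(B(\delta,v))\le10^{-3}$. If $v=(J,e)$, we also require the value of $y_J$ on $e$ to be the same for all members.
\end{definition}

We identify a main column $v$ with its bit $x_v$ when convenient.

\begin{proposition}\label{tangent}
Let $\cA_1,\cA_2$ be $(\delta,v)$-smooth samples, and let $B=B(\delta,v)$. Let $E$ be a set of main columns which are not shared by $\delta$ and are free for both samples. Suppose that $\df(B\cup E)\le2\cdot10^{-3}$ for both samples. Then there are $\omega_1\in\cA_1$ and $\omega_2\in\cA_2$ such that, among the columns in $E$ and the columns shared by $\delta$, only $v$ is selected by both.
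\end{proposition}
\begin{proof}
By Proposition~\ref{entropy}, both projections to $B\cup E$ are within $1/30$ of uniform. If $v$ is an own column, take members with complementary patterns on $E$.

Let $v$ be a main column, and $\delta=(J,\lin)$. At least $28/30$ of the patterns on $B\cup E$ occur in $\cA_1$ and have a complement occurring in $\cA_2$. Since $B\ne\emptyset$, at most half of all patterns have exactly $|B|/2$ ones in $B$. So we can take complementary patterns for which the two sums over $L_J$ are different. These sums total $|L_J|+1$, so by \eqref{code} no column $(J,e_j)$ is selected twice.

Finally let $v=(J,e)$. In each sample, read the three bits of $B$ after adding the fixed value of $y_J$ on $e$ modulo $2$. Require the reading $(1,1,0)$ in $\cA_1$ and $(1,0,1)$ in $\cA_2$. Then $e$ is the only pair in $S$ which is constant for both. In each sample, at least $1-8/30>1/2$ of the patterns on $E$ occur together with the required reading. So we can again make the patterns on $E$ complementary.
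\end{proof}

A type $\sigma$ \emph{matches} a pair $(v,a)$ if $h_v(\sigma)=a$. A \emph{$\delta$-table} is a set $K$ of at most $1100$ pairs $(v,a)$, with $a\in Y_v$, whose columns are distinct and are not shared by $\delta$. We write $K(\sigma)$ for the set of columns of those pairs in $K$ which $\sigma$ matches.

Given a coloring of $H$, a \emph{$(\sigma,\gamma)$-sample} is a sample $\cA$ such that $A(\sigma,\omega)$ is an edge of color $\gamma$ for every $\omega\in\cA$.

\begin{proposition}\label{tables}
Suppose that $H$ is colored with $2$-intersecting color classes. Let $\kappa$ be a $\delta$-fiber, let $v$ be shared by $\delta$, and let $\gamma$ be a color. There is a $\delta$-table $K$ such that the following holds for all but a proportion $M^{-1100}$ of the types $\sigma\in\kappa$: every $(\delta,v)$-smooth $(\sigma,\gamma)$-sample has a member which selects a column of $K(\sigma)$.
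\end{proposition}
\begin{proof}
In this proof all pairs $(w,a)$ have $w$ not shared by $\delta$. Let $X\subseteq\kappa$ have density at least $M^{-1100}$. Choose a maximal set $K$ of at most $1101$ pairs such that the set $X'$ of types in $X$ matching all of $K$ has density at least
$$
M^{-1100}\prod_{(w,a)\in K}\frac{M}{|Y_w|}
$$
in $\kappa$. The columns of $K$ are distinct, and (H3) gives $M^{|K|-1100}\le2$. Hence $K$ is a $\delta$-table. By maximality, each pair $(w,a)\notin K$ is matched by at most a proportion $M/|Y_w|$ of $X'$. Call $K$ a \emph{kernel} of $X$.

Let $X_1$ be the set of $\sigma\in\kappa$ which have a $(\delta,v)$-smooth $(\sigma,\gamma)$-sample. If its density is below $M^{-1100}$, use the empty table. Otherwise let $K_1$ be a kernel of $X_1$, with associated set $X_1'$. We claim that $K_1$ works.

If not, the set $X_2$ of types for which the conclusion fails has a kernel $K_2$, with associated set $X_2'$. Fix a smooth sample of color $\gamma$ for each type in $X_1'$. For each $\sigma\in X_2'$, fix such a sample in which no member selects a column of $K_1(\sigma)$. Choose $\sigma_1\in X_1'$ and $\sigma_2\in X_2'$ independently and uniformly, and let $\cA_1,\cA_2$ be their samples.

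Let $E_0$ be the set of columns of the pairs outside $K_1\cup K_2$ which both types match. Conditional on either type, each column $w$ lies in $E_0$ with probability at most $M/|Y_w|$. Each of the following therefore holds with probability $1-o(1)$.
\begin{itemize}
\item The type $\sigma_1$ matches no pair in $K_2\setminus K_1$. The failure probability is at most $1100M/q$.
\item All columns in $E_0$ are main. There are $M^{240+o(1)}$ other columns, each with range of size $M^{242}$.
\item No column in $E_0$ is fixed to $1$ for either sample. The failure probability is at most $2M^{15}/q$.
\item For each sample, $B(\delta,v)$ together with the free main columns of $E_0$ has deficit at most $2\cdot10^{-3}$. This follows from Proposition~\ref{entropy}(2), with $\eta=M/q$, and Markov's inequality.
\end{itemize}
Take such an outcome. Let $E$ consist of the columns of $E_0$ which are free for both samples, and let $\omega_1,\omega_2$ be given by Proposition~\ref{tangent}.

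By Observation~\ref{points}, every common point of $A(\sigma_1,\omega_1)$ and $A(\sigma_2,\omega_2)$ comes from a column $w$ which both configurations select and which has $h_w(\sigma_1)=h_w(\sigma_2)$. If $\delta$ does not share $w$, then $w\in E_0\cup K_1(\sigma_2)$. But no column of $E$ is selected twice, each column of $E_0\setminus E$ is fixed to $0$ for one sample, and $\omega_2$ selects nothing in $K_1(\sigma_2)$. So $\delta$ shares $w$, and $w=v$. Two edges of color $\gamma$ thus have exactly one common point, a contradiction.
\end{proof}

\subsection{Avoiding the tables}
A \emph{table system} assigns a $\delta$-table to each choice of a direction $\delta$, a $\delta$-fiber, a column $v$ shared by $\delta$, and $\gamma\in[c]$. This notion does not refer to the flags or to a coloring. There are $M^{990+o(1)}$ triples $(\delta,v,\gamma)$ at most, so there are at most $\exp(NM^{1000}/d)$ table systems.

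Given a table system, write $K_\sigma(\delta,v,\gamma)=K(\sigma)$, where $K$ is the table assigned to $v$, $\gamma$ and the $\delta$-fiber of $\sigma$. Fix three own columns $u_1,u_2,u_3$, with directions $\delta_1,\delta_2,\delta_3$, and put $K^i_\sigma(\gamma)=K_\sigma(\delta_i,u_i,\gamma)$. Recall that $\delta_i$ shares only $u_i$.

\begin{definition}
A \emph{clause} of $\sigma$ is a pair $\{v,v'\}$ of distinct columns such that, for some $i$ and $\gamma$, we have $v\in K_\sigma^i(\gamma)$, $v'\ne u_i$, and one of the following holds:
\begin{enumerate}
\item $v'\in K^j_\sigma(\gamma)$ for some $j$;
\item $v'\in K_\sigma(\delta,v,\gamma)$ for at least a quarter of the directions $\delta\in D(v)$.
\end{enumerate}
A \emph{fork} of $\sigma$ is a choice of $i$, $\gamma$, $v\in K^i_\sigma(\gamma)$, directions $\delta,\delta'\in D(v)$, and columns $v'\in K_\sigma(\delta,v,\gamma)$ and $v''\in K_\sigma(\delta',v,\gamma)$, such that $u_i,v',v''$ are distinct and $\delta$ does not share $v''$.

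The type $\sigma$ is \emph{regular} if it has no fork, no clause without a main column, at most $M^{27}$ clauses with exactly one main column, and at most $M^{54}$ clauses with two main columns.
\end{definition}

\begin{proposition}\label{regular}
For every table system, at least half of the types are regular.
\end{proposition}
\begin{proof}
Let $\sigma$ be uniformly random. Fix $\delta,v,\gamma$. For a column $w$, let $\phi_w(\sigma)$ be the value listed for $w$ in the table defining $K_\sigma(\delta,v,\gamma)$, or $*$ if $w$ is not listed. This function is constant on $\delta$-fibers, and $w\in K_\sigma(\delta,v,\gamma)$ means that $h_w(\sigma)=\phi_w(\sigma)$. At each type, at most $1100$ columns have $\phi_w\ne*$.

Now consider a conjunction of at most three such membership events, for distinct columns. Suppose that the last column is shared by none of the directions involved. Sum its probability over choices of the last column having range of size at least $y$. By (H4), the sum is at most $1100/y$ times the probability of the conjunction with the last event removed, plus an error of $M^{-2000}$ per term.

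For clauses, sum first over $v'$ and then over $v$. In case (2), average over $\delta\in D(v)$ and multiply by $4$. For forks, sum over $v''$, then $v'$, then the at most $M^{120}$ pairs $\delta,\delta'$, and then $v$. The definitions ensure the required condition on the last column at every step. There are fewer than $M^{1500}$ terms in all, so the errors are negligible.

After summing over $i$ and $\gamma$, the expected numbers of clauses with zero, one and two main columns are
$$
O(c/Q^2)=O(M^{-1}),\qquad O(c/(qQ))=O(M^{26}),\qquad O(c/q^2)=O(M^{53}).
$$
The expected number of forks is $O(cM^{120}/q^3)=O(M^{-42})$. Apply Markov's inequality.
\end{proof}

\begin{proposition}\label{flags}
The flags can be chosen so that, for every table system, at least $NM^{-15}$ types $\sigma$ are regular and have a subcube with the following properties:
\begin{enumerate}
\item at most $3M^{54}$ bits are fixed;
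\item no configuration in it selects both columns of a clause of $\sigma$;
\item all but a proportion $M^{-200}$ of its configurations are valid for $\sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose the flags independently and uniformly from their permitted columns. By (H1), a flag equals any given column with probability at most $2M^{-52}$.

Fix a table system and a regular type $\sigma$. Let $G$ be the graph on the main columns whose edges are the clauses with two main columns. Let $Z$ consist of the main columns which have degree greater than $\Delta=M^{20}$ in $G$, or which form a clause with a column that is not main. Then $|Z|\le2M^{34}+M^{27}\le M^{35}$.

Call a type $\tau$ far from $\sigma$ \emph{special} for $\sigma$ if $|C(\sigma,\tau)\setminus Z|<M^{22}$. By (H2) there are fewer than $M^{14}$ special types, and they do not depend on the flags. Let $F$ be the set of their flags $f(\sigma,\tau)$, and let $\Gamma(F)$ be its neighborhood in $G$. Then
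\begin{align*}
\bE|F\cap Z|&=O(M^{14+35-52}),\\
\bE[\text{number of edges of $G$ inside }F]&=O(M^{28+54-104}),\\
\bE|\Gamma(F)|&=O(M^{14+54-52}).
\end{align*}
So with probability at least $1/2$, the set $F$ misses $Z$, is independent in $G$, and has $|\Gamma(F)|\le M^{22}/2$. Call $\sigma$ \emph{lucky} if this happens.

By Proposition~\ref{regular} and Tur\'an's theorem, there is a set of at least $N/(5M^{14})$ regular types, none of which is special for another. The events that they are lucky depend on disjoint sets of flags. Hence at least $NM^{-15}$ types are lucky, except with probability $\exp(-\Omega(NM^{-14}))$. By a union bound, some choice of flags achieves this for all table systems.

It remains to construct the subcube for a lucky type $\sigma$. Let $G'$ be obtained from $G$ by deleting $Z\cup\Gamma(F)$. It has maximum degree at most $\Delta$. Go through its vertices in order, marking each independently with probability $1/(4\Delta)$. Let $T$ be the independent set of marked vertices with no earlier marked neighbor.

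Let $\tau$ be far from $\sigma$ and not special. The set $C'=C(\sigma,\tau)\cap V(G')$ has size at least $M^{22}/2$. Consider the sum, over marked vertices, of their numbers of neighbors in $C'$. It has mean at most $|C'|/4$ and independent terms in $[0,\Delta]$, so it is below $|C'|/2$ except with probability $\exp(-\Omega(M^2))$. In that case more than half of the vertices of $C'$ have no marked neighbor when they are reached. Each such vertex joins $T$ with conditional probability $1/(4\Delta)$. Chernoff's bound for the first $\lceil|C'|/2\rceil$ of these trials gives $|T\cap C'|\ge M^2/32$, again except with probability $\exp(-\Omega(M^2))$. Since $\ln N=o(M^2)$, we can fix $T$ so that this holds for all such $\tau$.

Fix the columns of $F$ to $1$. Fix to $0$ every main column outside $T\cup F$ which lies in a clause. This is a subcube satisfying (1). Property (2) holds because $T\cup F$ is independent in $G$ and misses $Z$. For (3), the validity conditions for special types are met by $F$. The remaining conditions fail with total probability at most $N2^{-M^2/32}$.
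\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{main}]
Choose the flags by Proposition~\ref{flags}. By Proposition~\ref{intersecting}, $H$ is an $r$-uniform intersecting hypergraph. Suppose that it has a coloring with $c$ colors and $2$-intersecting color classes.

Proposition~\ref{tables} provides a table system. The proportion of types which are exceptional in that proposition for at least one triple $(\delta,v,\gamma)$ is at most $M^{991-1100}<M^{-15}$. So some type $\sigma$ is never exceptional, is regular, and has a subcube as in Proposition~\ref{flags}. We work in this subcube.

\smallskip
\emph{Step 1: a large set of one color.} Take a random configuration in the subcube. All the sets $\alpha_J(i)$ have size $p$. By symmetry among the pairs $e_j$, the number of selected auxiliary columns therefore has the same distribution for every value of the main bits. Given those bits, it is a sum of $m$ independent terms in $[0,p^4]$, so it is within $M^{121}$ of its mean with probability at least $1/2$. The number of selected main columns is a shifted binomial with $2k-O(M^{54})$ trials. It takes each value within $2M^{121}$ of $k$ with probability $\Omega(k^{-1/2})$.

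Thus exactly $r$ columns are selected with probability at least $M^{-134}$. After discarding the invalid configurations, we obtain a color $\gamma$ and a $(\sigma,\gamma)$-sample $\cA$ of density at least $M^{-618}$. We will shrink $\cA$ by only a constant factor.

\smallskip
\emph{Step 2: a column listed twice.} Every sample is $(\delta_i,u_i)$-smooth. Since $\sigma$ is not exceptional, the members of $\cA$ which select no column of $K^i_\sigma(\gamma)$ have density less than $M^{-700}$. Also $|K^i_\sigma(\gamma)|\le1100$. Shrinking $\cA$ three times, we may assume that all its members select fixed columns $v_i\in K_\sigma^i(\gamma)$, for $i=1,2,3$.

No two of these columns form a clause. So $v_1\ne v_2$ implies $v_1=u_2$, and $v_1\ne v_3$ implies $v_1=u_3$. Hence $v_1=v_j$ for some $j\in\{2,3\}$. Call this column $v$. If $v=(J,e)$ is auxiliary, shrink $\cA$ by a factor of at most $2$ to fix the value of $y_J$ on $e$.

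\smallskip
\emph{Step 3: the sample avoids half of the tables at $v$.} Fix $i\in\{1,j\}$, and put $S_\delta=K_\sigma(\delta,v,\gamma)\setminus\{u_i\}$ for $\delta\in D(v)$. We claim that, for all but at most a quarter of these directions, every column of $S_\delta$ forms a clause with $v$.

If $\bigcup_\delta S_\delta$ has at most one element, this follows from the definition of a clause. Otherwise take distinct columns $w,w'$ in this union. A nonempty $S_\delta$ contains a column different from one of them, say from $w$. Since there is no fork, $\delta$ shares $w$. So $S_\delta$ is empty unless $\delta\in D(w)\cup D(w')$, and the claim follows from \eqref{overlap}.

Every column differs from $u_1$ or from $u_j$. Using both values of $i$, we find that for at least half of the directions $\delta\in D(v)$, every column of $K_\sigma(\delta,v,\gamma)$ forms a clause with $v$. For these directions, no member of $\cA$ selects a column of $K_\sigma(\delta,v,\gamma)$.

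\smallskip
\emph{Step 4: the sample is smooth in almost all directions.} Let $\delta$ be uniform in $D(v)$. We show that $\cA$ is $(\delta,v)$-smooth with probability $1-o(1)$. This is trivial if $v$ is an own column.

If $v$ is main, then $|D(v)|=M^{60}$, and each bit lies in $O(1)$ of the sets $B(\delta,v)$ by Proposition~\ref{design}. So $B(\delta,v)$ contains a fixed bit with probability $O(M^{-6})$. If $v$ is auxiliary, then $B(\delta,v)$ is undefined with probability $O(1/p)$, since only $2p$ of the $p^2$ elements of $W$ are dependent. Otherwise it consists of free bits.

In both cases, condition on $B(\delta,v)$ being defined and free. It then contains each bit with probability $O(p^{-2})$. By Proposition~\ref{entropy}(2), its expected deficit is $O(p^{-2}\ln M)=o(1)$. Markov's inequality completes this step.

\smallskip
By Steps 3 and 4, there is a direction $\delta$ such that $\cA$ is $(\delta,v)$-smooth and no member of $\cA$ selects a column of $K_\sigma(\delta,v,\gamma)$. So $\sigma$ is exceptional, a contradiction. Therefore $H$ needs more than $M^{483}$ colors.

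Given a large $n$, take the largest power $M$ of $16$ for which there are at most $n$ possible points, and add isolated vertices. Then $n=M^{482+o(1)}$, and so $b(n)>M^{483}>n^{1+1/500}$.
\end{proof}

\section{Growth of $b(n)$}\label{ub}

When $t$ is unrestricted, the number of parts needed in Larman's problem can be exponential in $\sqrt n$ \cite{KK93}. For $t=1$ it is polynomial, because covering by pairs is always available. We record the following elementary bound for comparison, and claim no novelty for it.

\begin{proposition}
We have $b(n)=O(n^{4/3})$.
\end{proposition}
\begin{proof}
Let $H$ be $r$-uniform and intersecting, with $r\ge2$. It suffices to find $O(n^{4/3})$ pairs of vertices such that every edge contains one of them.

If $r>n^{2/3}$, split the vertices into $r-1$ nearly equal classes, and take the $O(n^2/r)$ pairs lying within a class. If some vertex lies in all edges, take the $n-1$ pairs containing it. In the remaining case fix an edge $A$, and for each $a\in A$ fix an edge $A_a$ which misses $a$. Every edge contains a pair $\{a,a'\}$ with $a\in A$ and $a'\in A_a$. There are at most $r^2\le n^{4/3}$ such pairs.
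\end{proof}

Thus $n^{1.002}<b(n)=O(n^{4/3})$ for large $n$. The correct exponent remains open.

\end{document}
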